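\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\gr}{\mathfrak{gr}}
\newcommand{\HN}{\operatorname{HN}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\W}{\mathbb W}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Sreg}{\mathcal S_{\rm reg}}
\newcommand{\w}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
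\newtheorem{mydef}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{Hamiltonian Dynamics on the Helffer--Nourrigat Cone\\ and Quantum Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The phase space of a sub-Riemannian manifold is its Helffer--Nourrigat cone, a non-Hausdorff space of representations of nilpotent groups. We show that, for every equiregular filtration, the generic stratum of this cone carries a canonical Poisson structure. The eigenvalues of the principal symbol of a sub-Laplacian then become Hamiltonians, and we prove that their flows transport semiclassical measures, on a time scale fixed by the filtration. We deduce a quantum ergodicity theorem for all compact equiregular sub-Riemannian manifolds, with no restriction on the dimension, the step or the resonances. We also obtain a converse statement, and a geometric control condition that is necessary for the observability of the Schr\"odinger equation. Quantum ergodicity follows for examples of every step.
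\end{abstract}

\section{Introduction}

Let $M$ be a compact connected manifold with a smooth positive density $\mathrm dx$, and let $F^1\subset TM$ be a bracket generating subbundle with a metric. The sub-Laplacian is given locally by $\Delta=\sum X_i^*X_i$, where $(X_i)$ is an orthonormal frame of $F^1$. Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions, $\lambda_j$ the eigenvalues and $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. When $F^1=TM$, the geodesic flow governs $\Delta$ at high energy. Wave packets follow it, and if it is ergodic, the measures $|\varphi_j|^2\mathrm dx$ equidistribute along a subsequence of density one. This is the quantum ergodicity theorem \cite{CdV,Sh,Z87}. When $F^1\neq TM$, almost all eigenfunctions concentrate on $(F^1)^\perp\subset T^*M$, where the sub-Riemannian geodesic flow is stationary \cite{CHT1}. One must therefore first find the right classical dynamics.

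This has been done for particular geometries. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT1} proved quantum ergodicity on contact $3$-manifolds with ergodic Reeb flow, and later in the Grushin case \cite{CHT3}. Savale \cite{Sa} treated quasi-contact $4$-manifolds, where the dynamics follows abnormal curves. Benedetto \cite{B2} treated contact metric manifolds of any dimension. Propagation or invariance of semiclassical measures has been studied on groups of Heisenberg type and on nilmanifolds of step two \cite{FF,FFF,FL,Le}, on the Engel group \cite{B1}, and for the Martinet operator \cite{Ar}. Each of these works depends on the specific structure of its model.

There is a natural candidate for the phase space in general. The brackets of $F^1$ define a filtration $\F$, and a graded nilpotent Lie algebra $\g_x$ at each point. The principal symbol of $\Delta$ is a family of operators $H_\omega$, indexed by a set of irreducible representations $\omega$ of the corresponding groups \cite{AMY,HN}. This set is the Helffer--Nourrigat cone $\HN(\F)$. Cren \cite{Cr} decomposed it into Hausdorff strata. He asked whether it supports a Hamiltonian dynamics, with semiclassical measures, geometric control and quantum ergodicity in view.

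We answer this question for all equiregular filtrations, that is, those given by subbundles $F^1\subset\dots\subset F^r=TM$. In this case $\HN(\F)$ is the space of all coadjoint orbits in $\gr(\F)^*=\bigsqcup_x\g_x^*$. We work on its generic stratum $\Omega$, which is the union of the open Pedersen strata given by all local frames. The Lie--Poisson bracket induces the zero bracket on $\Omega$. The right bracket appears at a higher order in the dilation parameter.

\begin{thm}[Poisson structure]\label{T1}
Let $\F$ be an equiregular Lie filtration of depth $r$ on a manifold $M$. Then $\Omega$ is a smooth Hausdorff manifold, open and dense in $\HN(\F)$. There are an integer $1\le s\le r$ and a Poisson tensor $\Pi\not\equiv0$ on $\Omega$, depending only on $\F$, with the following property.

Take any smooth local section $\sigma\colon\Omega\to\gr(\F)^*$ and any splitting $\gr(\F)^*\cong T^*M$ of the filtration. Then, locally and for small $h>0$, the dilated section $\delta_{1/h}\circ\sigma$ is an embedding onto a symplectic submanifold of $T^*M$, and the Poisson tensor that it induces on $\Omega$ is
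\[h^s\,\Pi+O(h^{s+1}).\]
\end{thm}

In the Riemannian case $\Omega=T^*M$ and $s=1$. In the contact case $\Omega$ is the symplectization and $s=2$. Every value of $s$ occurs.

Return to a compact equiregular sub-Riemannian manifold. Each $H_\omega$ has discrete spectrum, and we consider the \emph{spectral variety}
\[\Sp=\{(\omega,E)\in\HN(\F)\times\R:\ E\in\operatorname{spec}H_\omega\}.\]
Let $\Sp_\Omega$ be its part over $\Omega$. Let $\Sreg\subset\Sp_\Omega$ be the set of points near which it is the graph of a function $E(\omega)$. This set is open and dense in $\Sp_\Omega$, and the function is smooth. The Hamiltonian vector field $X_E=\{E,\cdot\}$ for $\Pi$ thus defines a local flow $\Phi_t$ on $\Sreg$. A bounded family $u_h\in L^2(M)$, spectrally supported in $\{h^2\Delta\le R\}$, has a semiclassical measure on $\Sp$, whose projection on $M$ is the limit of $|u_h|^2\mathrm dx$.

\begin{thm}[propagation]\label{T2}
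Let $\gamma_t$ be the semiclassical measure of $\exp(-\ii th^{2-s}\Delta)u_h$. Then $\gamma_t(\Phi_t(B))=\gamma_0(B)$ for every Borel set $B\subset\Sreg$ on which $\Phi_t$ is defined.
\end{thm}

Theorem~\ref{T:transport} gives a version that holds across eigenvalue crossings.

The role of the Liouville measure is played by the \emph{Weyl measure} $\w$, a probability measure on $\Sp\cap\{E\le1\}$ built from the Plancherel measures. Its projection $\w_M$ on $M$ is the local Weyl measure of \cite{CHT3}. The field $X_E$ is defined $\w$-almost everywhere on $\Sp_\Omega$. We call \emph{invariant density} a bounded function $\rho\ge0$ on $\Sp$ such that $\int\rho\dd\w=1$ and $\int(X_Ea)\rho\dd\w=0$ for all $a\in C_c^\infty(\Omega\times\R)$. Let $\mathcal K$ be the weak closure of the set of projections on $M$ of the corresponding measures $\rho\w$. It is convex and contains $\w_M$. We say that the flow is \emph{complete} if $\w$-almost every point lies in $\Sreg$ and has a trajectory defined for all times.

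\begin{thm}[quantum ergodicity]\label{T3}
Let $M$ be a compact equiregular sub-Riemannian manifold, and $(\varphi_j)$ any orthonormal eigenbasis of $\Delta$.
\begin{enumerate}
\item[$(1)$] There is a set of indices of density one along which every weak limit of $|\varphi_j|^2\mathrm dx$ belongs to $\mathcal K$. In particular, if $\mathcal K=\{\w_M\}$, then $|\varphi_j|^2\mathrm dx\to\w_M$ along this set.
\item[$(2)$] If the flow is complete, the following are equivalent:
\begin{enumerate}
\item[{\rm(a)}] $\mathcal K=\{\w_M\}$;
\item[{\rm(b)}] the projection on $M$ of $\w$-almost every trajectory equidistributes towards $\w_M$;
\item[{\rm(c)}] for every real $f\in C^\infty(M)$ with $\int f\dd\w_M=0$,
\[\lim_{\varepsilon\to0}\ \limsup_{\lambda\to\infty}\ \frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}\ \sum_{|\lambda_k-\lambda_j|\le\varepsilon\lambda^{1-s/2}}|\la f\varphi_j,\varphi_k\ra|^2=0.\]
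\end{enumerate}
\end{enumerate}
\end{thm}

The terms $k=j$ in (c) give quantum ergodicity. In the Riemannian case, this kind of converse is due to Sunada and Zelditch \cite{Su,Z96}. The hypothesis $\mathcal K=\{\w_M\}$ can be checked in geometries far from the contact one.

\begin{cor}\label{C:examples}
Quantum ergodicity holds, for every choice of the density $\mathrm dx$, for the following structures:
\begin{enumerate}
\item[$(1)$] the $(2,3,5)$ structure of two closed oriented surfaces with distinct constant negative curvatures, rolling on each other without slipping or twisting;
\item[$(2)$] the structure of step $r\ge2$ on a compact quotient $\Gamma\backslash\mathrm{SL}_r(\R)$ with orthonormal frame given by the elementary matrices $e_{12},e_{23},\dots,e_{r-1,r},e_{r1}$.
\end{enumerate}
\end{cor}

The dynamics also constrains observability. On quotients of groups of Heisenberg type, the first assertion below is contained in \cite{FL}.

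\begin{cor}\label{C:control}
Let $O\subset M$ be open and $T>0$. Assume that $\|u\|^2\le C\int_0^T\|e^{-\ii t\Delta}u\|^2_{L^2(O)}\dd t$ for all $u\in L^2(M)$. If $s=2$, every trajectory of $\Phi$ defined on $[0,T]$ passes over $\overline O$. If $s\ge3$, then $O$ is dense.
\end{cor}

We do not construct a dynamics on the lower strata or over singular points, and we prove no sufficient condition for observability. Theorem~\ref{T1} does apply to the regular part of any singular Lie filtration.

The proofs use no normal form for $\Delta$. We correct the Casimir functions of the $\g_x$ until they Poisson commute with all functions up to $O(h^s)$. Kontsevich's formality theorem turns them into differential operators that commute with all differential operators up to $O(h^s)$. These observables do not depend on $\Delta$, which is why resonances between its eigenvalues never enter.

The paper is organized as follows. Section~\ref{S:generic} gives simultaneous classical and quantum charts on $\Omega$. Section~\ref{S:Poisson} proves Theorem~\ref{T1} and quantizes the bracket. Section~\ref{S:prop} proves Theorem~\ref{T2}. Section~\ref{S:QE} proves Theorem~\ref{T3} and Corollary~\ref{C:control}. Section~\ref{S:ex} computes the dynamics in examples and proves Corollary~\ref{C:examples}.

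\subsection*{Conventions and notations}
A nilpotent Lie algebra and its simply connected group are denoted by the same letter. A coadjoint orbit $\omega$ corresponds to a representation $\pi_\omega$ on $\mathcal H_\omega$, induced from a character $e^{\ii\xi}$ with $\xi\in\omega$. Real algebras are complexified without change of notation when they are compared with algebras of operators. The components of a manifold may have different dimensions. A set of indices $J$ has density one if $\#\{j\in J:\lambda_j\le\lambda\}\sim N(\lambda)$.

\section{The generic stratum of the Helffer--Nourrigat cone}\label{S:generic}

\subsection{Generalities on the adiabatic deformation}

An equiregular Lie filtration of depth $r$ consists of subbundles $0=F^0\subset\dots\subset F^r=TM$, with $F^{r-1}\ne TM$ and $[\Gamma F^i,\Gamma F^j]\subset\Gamma F^{i+j}$. The fibers $\g_x$ of $\gr(\F)=\bigoplus F^j/F^{j-1}$ are graded Lie algebras. We write $\delta_\lambda$ for the dilations of $\g_x$ and of $\g_x^*$. An \emph{adapted frame} on an open set $U$ is a frame $X_1,\dots,X_n$ with weights $\nu_1\ge\dots\ge\nu_n$, such that $F^j$ is spanned by the $X_i$ with $\nu_i\le j$. We write $[X_i,X_j]=\sum c_{ij}^kX_k$, so that $c_{ij}^k=0$ when $\nu_k>\nu_i+\nu_j$.

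The dual of the adiabatic Lie algebroid is the manifold
\[\mathfrak a\F^*=\bigl(T^*M\times\R^*\bigr)\sqcup\bigl(\gr(\F)^*\times\{0\}\bigr).\]
It has coordinates $(x,\xi,h)$, where $\xi_i=h^{\nu_i}\la p,X_i\ra$ for $p\in T^*_xM$ and $h\neq0$. The Poisson bracket of $T^*M$ extends smoothly to it:
\begin{equation}\label{E:bracket}
\{\xi_i,a\}=h^{\nu_i}X_ia\quad(a\in C^\infty(U)),\qquad \{\xi_i,\xi_j\}=\sum_kh^{\nu_i+\nu_j-\nu_k}c_{ij}^k\,\xi_k .
\end{equation}
We set $\PP=C^\infty(U)[\xi,h]$ and $\PP_0=\PP/h\PP$. A \emph{Casimir} is a central element of the Poisson algebra $\PP_0$. It defines a continuous function on $\HN(\F)|_U$.

Let $\A=\A(U)$ be the algebra of finite sums $\sum h^kP_k$, where $P_k$ is a differential operator of weighted order at most $k$. It is a free $C^\infty(U)[h]$-module on the ordered monomials in the $h^{\nu_i}X_i$. The quotient $\A_0=\A/h\A$ consists of sections of the bundle of enveloping algebras of the $\g_x$. We write $A_0$ for the class of $A$. None of these algebras depends on the frame, so they also make sense on $M$.

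The symmetrization $f\mapsto\widehat f$ is the $C^\infty(U)$-linear map $\PP_0\to\A_0$ sending $(\sum y_i\xi_i)^k$ to $(-\ii\sum y_iX_i)^k$. By the theorem of Dixmier and Kirillov \cite[Section~4.6]{CG}, it maps the Casimirs onto the center of $\A_0$, and
\begin{equation}\label{E:DK}
\pi_\omega(\widehat z)=z(\omega)\qquad\text{for every Casimir }z.
\end{equation}

\subsection{Darboux charts}

Let $d_{j,i}(x,\xi)$ be the rank of the upper left $j\times i$ corner of the matrix $(\{\xi_a,\xi_b\})$ at $h=0$. These are the coadjoint invariants that define the Pedersen stratification, see \cite[Section~3]{Cr}.

\begin{mydef}
A point of $\gr(\F)^*$ is \emph{generic} if, for some adapted frame, all the $d_{j,i}$ are constant near it. The set of orbits of generic points is denoted by $\Omega$.
\end{mydef}

Ranks are lower semicontinuous, so $\Omega$ is open and dense. The next result is a version with parameters of the structure theorems of Gelfand--Kirillov \cite{GK} and Vergne \cite{V}. We prove the two together, because we need them to be compatible. Let $\W$ be the algebra of polynomial differential operators on $\R^d$.

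\begin{prop}\label{P:Darboux}
Let $\omega_0\in\Omega$ lie over $x_0$. There are a coordinate neighborhood $U$ of $x_0$, an integer $d$ and a Casimir $\kappa$ on $U$, with $\kappa(\omega_0)\ne0$ and $\kappa(x,\cdot)\not\equiv0$ for all $x$, such that the following holds. Let $V=\{\kappa\neq0\}\subset\HN(\F)|_U$, and let $\RR$ be the algebra of quotients of Casimirs by powers of $\kappa$.
\begin{enumerate}
\item[$(1)$] We have $\PP_0[\kappa^{-1}]=\RR[t_1,\tau_1,\dots,t_d,\tau_d]$, where the $(t_j,\tau_j)$ are commuting canonical pairs. There are $z_1,\dots,z_{n-2d}\in\RR$ such that $(x,z)$ identifies $V$ with an open subset of $U\times\R^{n-2d}$, and $(x,z,t,\tau)$ identifies its preimage in $\gr(\F)^*$ with $V\times\R^{2d}$. Moreover $V\subset\Omega$.
\item[$(2)$] There is an isomorphism $\theta\colon\A_0[\widehat\kappa^{-1}]\to\RR\otimes\W$ such that each $\pi_\omega$, $\omega\in V$, is realized on $L^2(\R^d)$, with smooth vectors $\mathscr S(\R^d)$, by $\pi_\omega(A)=\theta(A)(\omega)$.
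\end{enumerate}
\end{prop}

\begin{proof}
Fix $\xi_0\in\omega_0$ and a frame in which this point is generic. We remove the generators one or two at a time. A stage of the construction consists of the following data.
\begin{itemize}
\item A set $\Lambda\subset\{1,\dots,n\}$, and an algebra $\RR$ of functions of $x$ and of the $\xi_l$ with $l<\min\Lambda$. These functions are rational in $\xi$ and defined at $(x_0,\xi_0)$.
\item A Lie algebra $L$ over $\RR$ with basis $e$, $(Y_l)_{l\in\Lambda}$. Here $e$ is central, and $[L,Y_l]$ lies in the span of $e$ and of the $Y_{l'}$ with $l'<l$. Let $S(L)$ be its symmetric Poisson algebra with $e=1$. Let $\mathcal U(L)$ be its enveloping algebra, normalized by $\ii[\widehat Y,\widehat Y']=\widehat{[Y,Y']}$ and $\widehat e=1$.
\item Some canonical pairs $(t,\tau)$, and isomorphisms of $S(L)[t,\tau]$ and $\mathcal U(L)\otimes\W$ with localizations of $\PP_0$ and $\A_0$ at central elements.
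\item For each $l\le n$, a function $\eta_l$. It equals $Y_l$ if $l\in\Lambda$, and otherwise it is an element of $\RR$ or a member of a pair. It has the form $a_l\xi_l+b_l$, where $a_l$ does not vanish and $a_l,b_l$ depend only on $x,\xi_1,\dots,\xi_{l-1}$.
\end{itemize}
We start with $\RR=C^\infty(U)$, $L=\RR e\oplus\Gamma(\gr(\F))$ and $\eta=\xi$.

Let $j=\min\Lambda$ and write $[Y_l,Y_j]=c_le$. Let $i$ be the first index with $c_i(x_0,\xi_0)\ne0$, and put $i=n+1$ if there is none. The change of variables $\xi\mapsto\eta$ is triangular, so the ranks $d_{a,b}$ can be computed on the matrix of brackets of the $\eta_l$. In this matrix, a row of index less than $j$ is zero, or has a single entry $\pm1$ in a column outside $\Lambda$. Row $j$ has the entries $-c_l$ in the columns $l\in\Lambda$, and zeros elsewhere. Since $d_{j,i-1}$ is locally constant, the $c_l$ with $l<i$ vanish near $(x_0,\xi_0)$. They are rational in $\xi$, so they vanish identically after shrinking $U$.

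If $i=n+1$, then $Y_j$ is central. We remove $j$ from $\Lambda$, replace $\RR$ by $\RR[Y_j]$, and replace $Y_j$ by $Y_je$ in the brackets. This changes neither $S(L)$ nor $\mathcal U(L)$.

Otherwise we invert $c_i$ and put $q=Y_j$, $p=Y_i/c_i$. The centralizer $L_0$ of $q$ is an ideal, with basis $e$, $q$ and the $Y_l-c_lp$ for $l\ne i,j$. Since $c_l=0$ for $l<i$, the algebra $L'=L_0/\RR q$ has the required triangular form. The formulas
\begin{equation}\label{E:induction}
p\mapsto\tau,\qquad Y\mapsto\sum_k\frac{t^k}{k!}\,(\ad_p^kY\bmod q)\quad(Y\in L_0)
\end{equation}
define a Poisson morphism $S(L)\to S(L')[t,\tau]$, where $\{\tau,t\}=1$. Its inverse is
\[\tau\mapsto p,\qquad t\mapsto q,\qquad (Y\bmod q)\mapsto\sum_k\frac{(-q)^k}{k!}\ad_p^kY .\]
The same formulas, with $\tau=-\ii\partial_t$, identify $\mathcal U(L)$ with the tensor product of $\mathcal U(L')$ and the Weyl algebra in one variable. We take $\eta_j=t$ and $\eta_i=\tau$. The formula for the inverse shows that the new $\eta_l$ are still triangular.

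We stop when $\Lambda$ is empty, so that $S(L)=\mathcal U(L)=\RR$. The $z_a$ are the variables that were adjoined to $\RR$. The classical isomorphism gives the coordinates of (1). The orbits are the symplectic leaves, hence the level sets of $(x,z)$. The matrix of brackets of the $\eta_l$ is now constant, so $V\subset\Omega$.

The quantum isomorphism is $\theta$. Evaluate the coefficients at $\omega\in V$. The first operation then divides out a central element that acts trivially. In the second, \eqref{E:induction} is the derivative of the representation induced from the subgroup $L_0$. This is Kirillov's inductive construction of $\pi_\omega$, for which the smooth vectors are the Schwartz functions \cite[Sections~2.2 and~4.1]{CG}.

Finally, clearing denominators, we have inverted one Casimir $\kappa_1$ in $\PP_0$ and one central element $\widehat\kappa_2$ in $\A_0$. By \eqref{E:DK} we have $\theta(\widehat z)=z$ for every Casimir. So $\kappa_1$ and $\kappa_2$ are both units of $\RR$, and we take $\kappa=\kappa_1\kappa_2$, shrinking $U$ once more.
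\end{proof}

We call $V$ a \emph{Darboux chart}. These charts define the smooth structure on $\Omega$ for which the quotient map is a submersion. The space $\Omega$ is Hausdorff, because $\kappa$ separates the points of $V$ from the other orbits over $U$.

\section{Poisson structure on the generic stratum}\label{S:Poisson}

\subsection{Almost central functions}

A smooth function on an open subset of $\mathfrak a\F^*$ is \emph{$\ell$-central} if its Hamiltonian vector field is divisible by $h^\ell$. A smooth function of $\ell$-central functions is $\ell$-central. Let $f$ be a function on an open subset of $\Omega$. An \emph{extension} of $f$ is a smooth function $\widetilde f$, defined near the preimage of this subset in $\{h=0\}$, that restricts to $f$.

We call an integer $\ell\ge1$ \emph{admissible} if every point of $\Omega$ has local coordinates with $\ell$-central extensions. All smooth functions then have such extensions locally, and we set
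\[\{f,g\}_\ell=h^{-\ell}\{\widetilde f,\widetilde g\}\big|_{h=0}.\]
This is a Poisson analogue of Hayashi's bracket on the center of a deformed algebra \cite{Ha}. It does not depend on the extensions, because $\{hb,\widetilde g\}=O(h^{\ell+1})$ for every smooth $b$. By the Jacobi identity, $\{\widetilde f,\widetilde g\}$ is $2\ell$-central. So $h^{-\ell}\{\widetilde f,\widetilde g\}$ is $\ell$-central, and in particular it is constant on the orbits at $h=0$. It follows that $\{\cdot,\cdot\}_\ell$ is a Poisson bracket on $\Omega$. It vanishes if $\ell+1$ is admissible.

The integer $1$ is admissible. The function $\xi_1$ has weight $r$, so it is a Casimir. By \eqref{E:bracket}, the Hamiltonian field of any extension of $\xi_1$ has component $h^r(1+O(h))$ along $X_1$. Admissible integers are therefore at most $r$.

\begin{mydef}
We denote by $s$ the largest admissible integer, and by $\Pi$ the Poisson tensor of $\{\cdot,\cdot\}_s$. For a function $f$ on $\Omega$ we write $X_f=\{f,\cdot\}_s$.
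\end{mydef}

\begin{lem}\label{L:lift}
In a Darboux chart, every $f\in\RR$ has an $s$-central extension in $\PP[\kappa^{-1}]$. Moreover $\Pi\not\equiv0$ on $\Omega$.
\end{lem}

\begin{proof}
Suppose that $f\in\RR$ has an $\ell$-central extension $\widetilde f\in\PP[\kappa^{-1}]$, with $\ell\le s$. This is true for $\ell=1$. Then $h^{-\ell}\{\widetilde f,\cdot\}|_{h=0}$ is a derivation of the Poisson algebra $\RR[t,\tau]$, and its restriction to $\RR$ is $\{f,\cdot\}_\ell$. Suppose that $\{\cdot,\cdot\}_\ell=0$. The derivation is then a symplectic vector field in $(t,\tau)$ with polynomial coefficients. It equals $\{b,\cdot\}$ for some $b\in\RR[t,\tau]$, and $\widetilde f-h^\ell b$ is $(\ell+1)$-central.

This applies to every $\ell<s$, which proves the first assertion. If $\Pi$ were identically zero, it would apply to $\ell=s$ in every chart, and $s+1$ would be admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
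Only the last assertion remains. Use a frame compatible with the splitting, and let $\phi_1=\dots=\phi_{2d}=0$ be local equations for the image of $\sigma$ in the variables $(x,\xi)$. For $h>0$, the same equations define the image $C_h\subset T^*M$ of $\delta_{1/h}\circ\sigma$. The section is complementary to the symplectic leaves at $h=0$. So the matrix $(\{\phi_a,\phi_b\})$ has a smooth inverse $(C^{ab})$ for small $h$. Hence $C_h$ is symplectic, and its bracket is given by Dirac's formula. For $s$-central extensions, this formula reads
\[\{\widetilde f,\widetilde g\}-\sum_{a,b}\{\widetilde f,\phi_a\}C^{ab}\{\phi_b,\widetilde g\}=h^s\{f,g\}_s+O(h^{s+1}),\]
since the sum is $O(h^{2s})$. Extensions of coordinates on $\Omega$ restrict to coordinates on $C_h$ that depend smoothly on $h$ up to $h=0$. The expansion follows.
\end{proof}

We call a Casimir \emph{slow} if it has an $s$-central extension in $\PP$, that is, without denominators.

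\begin{lem}\label{L:slow}
In a Darboux chart, let $f\in\RR$ and $\chi\in C^\infty(U)$. For all large $m$, the function $\chi\kappa^mf$ is a slow Casimir, with an extension supported over $\operatorname{supp}\chi$.

Every $a\in C_c^\infty(\Omega\times\R)$, extended by zero to $\HN(\F)\times\R$, is a finite sum of functions $\Psi(f_0,\dots,f_k,E)$ of the following kind. The $f_i$ are slow Casimirs whose extensions are compactly supported in $x$ in a chart, $\{f_0\ne0\}\subset\Omega$, and $\Psi$ is smooth and vanishes when its first argument is close to $0$.
\end{lem}

\begin{proof}
Take extensions $\widetilde f$, $\widetilde\kappa=\kappa+hb$ and $\widetilde x$ as in Lemma~\ref{L:lift}. The function $\chi(\widetilde x)\widetilde\kappa^m\widetilde f$ is $s$-central, and so is its Taylor polynomial of degree $s-1$ in $h$. This polynomial is supported over $\operatorname{supp}\chi$. Since
\[\widetilde\kappa^m\equiv\sum_{j<s}\tbinom mj\kappa^{m-j}h^jb^j\pmod{h^s},\]
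it lies in $\PP$ for large $m$. It is $s$-central on the dense set $\{\kappa\ne0\}$, hence everywhere.

For the second assertion, take $\chi$ compactly supported. Put $f_0=\chi\kappa^m$ and $f_i=f_0y_i$, where $y=(x,z)$ are the coordinates of $V$. By a partition of unity, we may assume that $a$ is supported in $\{f_0\ne0\}\times\R$. There $a$ is a smooth function of $E$ and of the $f_i/f_0$, and we multiply it by a cutoff in $f_0$.
\end{proof}

\subsection{Quantization of slow Casimirs}

We use the following form of the formality theorem. The identities \eqref{E:Manchon} are \cite[Theorems~III.3 and~III.4]{Ma}.

\begin{thm}[Kontsevich \cite{Ko}, Manchon \cite{Ma}]\label{T:Kont}
Let $P$ be a Poisson tensor on an open subset of a real vector space, and write $Z_f=\{f,\cdot\}$. There exist, as formal series in $\hbar$:
\begin{itemize}
\item an associative product $f\star g=fg+\frac\hbar2\{f,g\}+O(\hbar^2)$ with unit $1$;
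\item a linear map $I=\mathrm{id}+O(\hbar)$ on functions;
\item a linear map $K$ from vector fields to differential operators, and a bilinear map $J$ from pairs of vector fields to functions.
\end{itemize}
They satisfy
\begin{equation}\label{E:Manchon}
[If,g]_\star=\hbar K(Z_f)g,\qquad [If,Ig]_\star=\hbar\, I\{f,g\}+\hbar^2J(Z_f,Z_g).
\end{equation}
The coefficient of $\hbar^k$ in $\star$, $I$, $K$ or $J$ is a universal linear combination of terms indexed by oriented graphs without loops or double arrows. In such a graph, $k$ vertices carry $P$ and the others carry the arguments. Each vertex emits one arrow per tensor index, and each arrow differentiates its target.
\end{thm}

We apply this to the bracket \eqref{E:bracket} in the coordinates $(x,\xi)$, with $h$ as a parameter. Each factor $P$ lowers the ordinary degree in $\xi$ by one. So all the series are finite on polynomial arguments, and we can set $\hbar=-\ii$.

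\begin{lem}\label{L:Op}
There is a $\mathbb C[h]$-algebra isomorphism $\Op\colon(\PP,\star)\to\A$, local in $x$, such that the class of $\Op(If)$ in $\A_0$ is the symmetrization of $f|_{h=0}$.
\end{lem}

\begin{proof}
For $a,b\in C^\infty(U)$, counting degrees gives
\[a\star b=ab,\qquad[\xi_i,a]_\star=-\ii h^{\nu_i}X_ia,\qquad a\xi_i=a\star\xi_i-\tfrac\ii2h^{\nu_i}X_ia .\]
The series $\xi_i\star\xi_j$ stops at order two. At this order each argument receives exactly one arrow, because it is linear and $1$ is a unit. The two other arrows join the two copies of $P$, one in each direction. The resulting term is symmetric in $i$ and $j$, so $[\xi_i,\xi_j]_\star=-\ii\{\xi_i,\xi_j\}$.

These are the relations satisfied by the functions and the operators $-\ii h^{\nu_i}(X_i+\frac12\operatorname{div}X_i)$. Both algebras are free on the ordered monomials in their generators, and the relations suffice to reorder any word. Matching the generators therefore defines $\Op$.

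At $h=0$, the only components of $P$ are $\{\xi_i,\xi_j\}=\sum c_{ij}^k\xi_k$, summed over $\nu_k=\nu_i+\nu_j$. Let $l=\sum y_i\xi_i$. Consider a graph with at least one vertex $P$, whose arguments are powers of $l$. If some vertex $P$ sends both arrows to the arguments, the term vanishes, because $\sum c_{ij}^ky_iy_j=0$. Otherwise the vertices $P$ contain an oriented cycle. In a non-zero term, the weight of the index would decrease strictly along this cycle, which is impossible. Thus $I(l^a)=l^a$ and $l^a\star l^b=l^{a+b}$ at $h=0$. Both operations are $C^\infty(U)$-linear at $h=0$, and the claim follows.
\end{proof}

\begin{prop}\label{P:quant}
Let $f$ be a slow Casimir with $s$-central extension $\widetilde f\in\PP$, and let $F=\Op(I\widetilde f)$. Then $F_0=\widehat f$ and $[F,\A]\subset h^s\A$. Let $D_f$ be the derivation of $\A_0$ induced by $\ii h^{-s}[F,\cdot]$. In any Darboux chart over an open subset of $U$, there is $T\in\RR\otimes\W$ such that
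\begin{equation}\label{E:derivation}
\theta(D_fA)=(X_f\otimes1)\theta(A)+[T,\theta(A)],\qquad A\in\A_0 .
\end{equation}
\end{prop}

\begin{proof}
The field $Z_{\widetilde f}$ is divisible by $h^s$, so the first identity in \eqref{E:Manchon} gives $[F,\A]\subset h^s\A$. Let $g$ be another slow Casimir. Then $J(Z_{\widetilde f},Z_{\widetilde g})$ is divisible by $h^{2s}$. The second identity and Lemma~\ref{L:Op} give
\[D_f\,\widehat g=\widehat{\{f,g\}_s}.\]
The derivation $D_f$ extends to the localization $\RR\otimes\W$ and preserves its center $\RR$. By Lemma~\ref{L:slow}, each element of $\RR$ is a quotient $\kappa^mg/\kappa^m$ of slow Casimirs. So $D_f=X_f$ on $\RR$. The difference $D_f-X_f\otimes1$ is an $\RR$-linear derivation of a Weyl algebra in characteristic zero, hence it is inner.
\end{proof}

\section{Propagation of semiclassical measures}\label{S:prop}

From now on, $M$ is a compact equiregular sub-Riemannian manifold. We write $H=h^2\Delta\in\A(M)$ and $H_\omega=\pi_\omega(H_0)$. We use three standard facts.

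First, by the estimates of Rothschild and Stein \cite{RS}, for each $A\in\A(M)$ there are $C$ and $k$ such that
\begin{equation}\label{E:RS}
\|Au\|\le C\|(1+H)^ku\|,\qquad u\in C^\infty(M),\quad 0<h\le1 .
\end{equation}

Second, $H_\omega$ is essentially self-adjoint with compact resolvent, and the smooth vectors of $\pi_\omega$ are the vectors in the domain of all its powers, see \cite[Chapter~4]{FR}.

Third, let $\TT=(M\times M\times(0,1])\sqcup(\gr(\F)\times\{0\})$ be the tangent groupoid \cite{Ew,vEY}. Then $C^*(\TT)$ is a continuous field over $[0,1]$. Its fiber at $h>0$ is the algebra of compact operators on $L^2(M)$. Its fiber at $0$ is $C^*(\gr(\F))$, a separable algebra of type~I with spectrum $\HN(\F)$. The elements of $\A(M)$ are invariant differential operators on $\TT$, hence multipliers of $C_c^\infty(\TT)$.

We will use the mollifiers
\[e^\varepsilon u=\sum_\alpha\chi_\alpha\int\varepsilon^{-n}\beta(y/\varepsilon)\;u\circ\exp\Bigl(\sum_iy_ih^{\nu_i}X_i^\alpha\Bigr)\dd y .\]
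Here $(\chi_\alpha)$ is a partition of unity, the $X^\alpha$ are adapted frames, and $\beta\in C_c^\infty(\R^n)$ has integral $1$. For small $\varepsilon$ we have $e^\varepsilon\in C_c^\infty(\TT)$, with bounded norm. As $\varepsilon\to0$, the operators $\pi_\omega(e^\varepsilon_0)$ and their adjoints tend to $1$ strongly, on $\mathcal H_\omega$ and on the space of smooth vectors. By \eqref{E:RS},
\begin{equation}\label{E:moll}
\|e^\varepsilon u-u\|\le C\varepsilon\|(1+H)^ku\|.
\end{equation}

With the constants of \eqref{E:RS}, the element $(e^\varepsilon)^*\bigl(C^2(1+H)^{2k}-A^*A\bigr)e^\varepsilon$ is positive for $h>0$. It is positive at $h=0$ by continuity of the field. Letting $\varepsilon\to0$, we get, for all $\omega$ and all smooth vectors $\psi$,
\begin{equation}\label{E:RSrep}
\|\pi_\omega(A_0)\psi\|\le C\|(1+H_\omega)^k\psi\|.
\end{equation}
In particular, Casimirs on $M$ are bounded on each set $\Sp\cap\{E\le R\}$.

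\subsection{Velocities on the spectral variety}

In a Darboux chart, $H_\omega$ is an element of $\W$ whose coefficients are smooth in $\omega$. Let $\psi\in\ker(H_\omega-E)\otimes\ell^2$ be a unit vector. Its \emph{velocity} $v(\psi)\in T_\omega\Omega$ is defined by
\[v(\psi)f=-\la(X_fH_\omega)\psi,\psi\ra,\qquad f\in C^\infty(\Omega).\]
We have $\la[T,H_\omega]\psi,\psi\ra=0$ for $T\in\W$. So \eqref{E:derivation} gives
\begin{equation}\label{E:velocity}
v(\psi)f=-\la\pi_\omega(D_fH_0)\psi,\psi\ra\qquad\text{for slow }f.
\end{equation}
The differentials of slow Casimirs span $T_\omega^*\Omega$, so $v(\psi)$ does not depend on the chart. Let $\mathcal V(\omega,E)$ be the set of these velocities. By \eqref{E:RSrep}, it is locally bounded on $\Sp_\Omega$.

\begin{lem}\label{L:bands}
The eigenvalues $E_1(\omega)\le E_2(\omega)\le\cdots$ of $H_\omega$ are locally Lipschitz on $\Omega$. For almost every $\omega$ and all $j$, we have $\mathcal V(\omega,E_j(\omega))=\{X_{E_j}(\omega)\}$. The set $\Sreg$ is open and dense in $\Sp_\Omega$. It is locally the graph of a smooth function $E$, and $\mathcal V=\{X_E\}$ on it.
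\end{lem}

\begin{proof}
Since $\theta$ is onto, \eqref{E:RSrep} bounds each Schwartz seminorm of $\psi$ by some $C\|(1+H_\omega)^k\psi\|$, locally uniformly in $\omega$. So the unit vectors of the spectral subspaces $\{H_\omega\le R\}$ stay locally in a bounded subset of $\mathscr S(\R^d)$. Using them as test vectors for nearby $\omega$, the min-max principle gives the Lipschitz bound.

Fix $(\omega_0,E)\in\Sp_\Omega$, and let $\zeta$ run over a small circle around $E$. For $\omega$ near $\omega_0$, the resolvents $(H_\omega-\zeta)^{-1}$ are equicontinuous on $\mathscr S(\R^d)$, by the same bound. The resolvent identity then shows that $\omega\mapsto(H_\omega-\zeta)^{-1}\psi\in\mathscr S(\R^d)$ is smooth for each Schwartz function $\psi$. Hence the spectral subspace enclosed by the circle has a smooth orthonormal frame. In this frame, $H_\omega$ is a smooth Hermitian matrix $B(\omega)$. We have $B(\omega_0)=E$, and $\mathrm dB(\omega_0)$ is the compression of $\mathrm dH_\omega$ to the eigenspace.

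The one-sided derivative of the lowest eigenvalue of $B$ in a direction $y$ is the lowest eigenvalue of $\mathrm dB(\omega_0)y$. If the $E_j$ are differentiable at $\omega_0$, this quantity is odd in $y$, which forces $\mathrm dB(\omega_0)y$ to be scalar. Then $v(\psi)f=-X_fE_j=X_{E_j}f$. By Rademacher's theorem, this holds for almost every $\omega_0$.

Near a point of $\Sreg$ the matrix $B$ is scalar, so $E$ is smooth and the same formula holds. Finally, any non-empty open subset of $\Sp_\Omega$ contains a point where the multiplicity is minimal. The eigenvalue cannot split near such a point, which is therefore in $\Sreg$.
\end{proof}

\subsection{Semiclassical measures}

Fix a sequence $h\to0$. To avoid repeated extractions, we fix a free ultrafilter on it, and $\lim$ denotes the limit along this ultrafilter. A \emph{localized family} is a bounded family $u_h\in L^2(M)\otimes\ell^2$ such that $u_h=1_{[0,R]}(H)u_h$ for some $R$. The factor $\ell^2$ allows for mixed states. The next construction follows the operator-valued measures of Fermanian Kammerer and Fischer \cite{FF}.

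\begin{prop}\label{P:measure}
Let $u_h$ be a localized family. There are a measure $\mu$ on $\HN(\F)$ and a square integrable field $\psi(\omega)\in\mathcal H_\omega\otimes\ell^2$, spectrally supported in $\{H_\omega\le R\}$, such that
\[\lim\la Au_h,u_h\ra=\int\la\pi_\omega(A_0)\psi(\omega),\psi(\omega)\ra\dd\mu(\omega)\]
for all $A\in C^*(\TT)$ and all $A\in\A(M)$.
\end{prop}

\begin{proof}
The algebra $C^*(\TT)$ acts on the Hilbert ultrapower of $L^2(M)\otimes\ell^2$ through its fiber at $0$. Let $\psi$ be the class of $(u_h)$, and let $\psi_A$ be the class of $(Au_h)$ for $A\in\A(M)$. By \eqref{E:RS} and \eqref{E:moll}, the vector $\psi_A$ is the limit of $e^\varepsilon\psi_A=(e^\varepsilon A)\psi$. So $\psi$ and all the $\psi_A$ lie in the closure of $C^*(\gr(\F))\psi$. This separable representation embeds in a direct integral $\int^\oplus\pi_\omega\otimes1_{\ell^2}\dd\mu$ \cite[Section~8.6]{Di}.

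Write the identity $e^\varepsilon\psi_A=(e^\varepsilon A)\psi$ in each fiber, pair it with a smooth vector $\phi$, and let $\varepsilon\to0$ along a sequence. For almost every $\omega$ we obtain
\[\la\psi_A(\omega),\phi\ra=\la\psi(\omega),\pi_\omega(A_0^*)\phi\ra .\]
Let $\psi^E(\omega)$ be the component of $\psi(\omega)$ in the eigenspace for $E$. Taking $A=H^j$ and eigenvectors $\phi$, we get $\int\sum_EE^{2j}\|\psi^E\|^2\dd\mu\le CR^{2j}$ for all $j$. So $\psi^E=0$ for $E>R$, almost everywhere. Hence $\psi(\omega)$ is a smooth vector and $\psi_A(\omega)=\pi_\omega(A_0)\psi(\omega)$.
\end{proof}

\begin{mydef}
The \emph{semiclassical measure} of $u_h$ is the measure on $\Sp$ given by
\[\int a\dd\gamma=\int\sum_Ea(\omega,E)\,\|\psi^E(\omega)\|^2\dd\mu(\omega).\]
\end{mydef}

The measure of a Borel set is the value of the functional $\la\,\cdot\,\psi,\psi\ra$ on a projection in the bidual of $C^*(\gr(\F))$. So $\gamma$ depends only on this functional, and it is additive under direct sums of families. By \eqref{E:DK},
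\begin{equation}\label{E:moments}
\lim\la Au_h,u_h\ra=\int z(\omega)E^j\dd\gamma\qquad\text{if }A_0=\widehat z\,H_0^j\text{ with $z$ a Casimir}.
\end{equation}
In particular, $\gamma$ projects to the weak limit of $|u_h|^2\mathrm dx$.

\begin{lem}\label{L:mult}
Let $\chi\in C_c^\infty(\R)$, and let $A\in\A(M)$ satisfy $A_0=\widehat z$ for a Casimir $z$. Then $\chi(H)Au_h=A\chi(H)u_h+O(h)$ in $L^2$, and the localized family $\chi(H)Au_h$ has measure $|\chi(E)z(\omega)|^2\gamma$.
\end{lem}

\begin{proof}
We have $[H,A]\in h\A(M)$. Duhamel's formula and \eqref{E:RS} give $\|[e^{\ii tH},A]u_h\|\le Ch|t|$, and the first assertion follows by Fourier inversion. Approximating $\chi$ by polynomials on $[0,R]$, we see that the class of $A\chi(H)u_h$ is the field $z(\omega)\chi(H_\omega)\psi(\omega)$.
\end{proof}

\subsection{The transport equation}

Let $U(t)=\exp(-\ii th^{-s}H)$.

\begin{thm}\label{T:transport}
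Let $u_h$ be a localized family, and let $\gamma_t$ be the measure of $u_h(t)=U(t)u_h$. For $t_1<t_2$, there is a measurable field $v$ on $\Sp_\Omega$, with $v(\omega,E)\in\mathcal V(\omega,E)$ almost everywhere, such that
\begin{equation}\label{E:transport}
\int a\dd\gamma_{t_2}-\int a\dd\gamma_{t_1}=\int_{t_1}^{t_2}\!\!\int(va)\dd\gamma_t\dd t,\qquad a\in C_c^\infty(\Omega\times\R).
\end{equation}
\end{thm}

\begin{proof}
We regard $\bar u_h=(u_h(t))_{t_1\le t\le t_2}$ as a localized family, with $L^2([t_1,t_2],\ell^2)$ in place of $\ell^2$. Let $\mu$, $\psi$ and $\bar\gamma$ be the corresponding objects. We define $v(\omega,E)$ as the velocity of $\psi^E(\omega)/\|\psi^E(\omega)\|$.

\emph{Step 1: different eigenspaces decouple.} For $A\in\A(M)$ we have
\[\la\ii[H,A]\bar u_h,\bar u_h\ra=h^s\bigl[\la Au_h(t),u_h(t)\ra\bigr]_{t_1}^{t_2}\longrightarrow0 .\]
By \eqref{E:RSrep}, the function $\tau\mapsto\int\la\pi_\omega(A_0)e^{-\ii\tau H_\omega}\psi,e^{-\ii\tau H_\omega}\psi\ra\dd\mu$ is real analytic. Applying the limit above to iterated commutators, we see that all its derivatives vanish at $0$. So it is constant. Averaging over long intervals in $\tau$ gives
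\begin{equation}\label{E:diag}
\lim\la A\bar u_h,\bar u_h\ra=\int\sum_E\la\pi_\omega(A_0)\psi^E,\psi^E\ra\dd\mu .
\end{equation}

\emph{Step 2: polynomial observables.} By Lemma~\ref{L:slow}, we may assume that $a=\Psi(f_0,\dots,f_k,E)$. Let $F_i\in\A(M)$ be the operators of Proposition~\ref{P:quant}. Let $Q$ be a monomial, and let $A=Q(F_0,\dots,F_k,H)$, with the powers of $H$ on the right. Then
\begin{equation}\label{E:Heis}
\frac{\mathrm d}{\mathrm dt}\la Au_h(t),u_h(t)\ra=\la A'u_h(t),u_h(t)\ra,\qquad A'=\ii h^{-s}[H,A]\in\A(M).
\end{equation}
Since the $\widehat f_i$ are central, $A'_0=-\sum_i(D_{f_i}H_0)\,(\partial_iQ)(\widehat f,H_0)$. We integrate \eqref{E:Heis} and apply \eqref{E:moments} and \eqref{E:diag}. This gives
\begin{equation}\label{E:poly}
\int Q(f,E)\dd\gamma_{t_2}-\int Q(f,E)\dd\gamma_{t_1}=\int\sum_ib_i\,(\partial_iQ)(f,E)\dd\bar\gamma,
\end{equation}
where $b_i=-\la\pi_\omega(D_{f_i}H_0)\psi^E,\psi^E\ra/\|\psi^E\|^2$. The $b_i$ are bounded by \eqref{E:RSrep}, and $b_i=vf_i$ over $\Omega$ by \eqref{E:velocity}.

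By \eqref{E:Heis}, the functions $\la Au_h(t),u_h(t)\ra$ are Lipschitz in $t$, uniformly in $h$. Their limit is therefore uniform on $[t_1,t_2]$, and
\begin{equation}\label{E:average}
\int Q(f,E)\dd\bar\gamma=\int_{t_1}^{t_2}\!\!\int Q(f,E)\dd\gamma_t\dd t .
\end{equation}

\emph{Step 3: approximation.} The map $(f,E)$ is bounded on $\Sp\cap\{E\le R\}$. Approximating $\Psi$ by polynomials in $C^1$ on a cube, we may replace $Q$ by $\Psi$ in \eqref{E:poly} and \eqref{E:average}. The second identity shows that $\bar\gamma=\int_{t_1}^{t_2}\gamma_t\dd t$ over $\Omega$. In the first, the integrand on the right vanishes outside $\{f_0\ne0\}\subset\Omega$, and it equals $va$ over $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The set $\Sreg$ is a submanifold of $\Omega\times\R$, open in $\Sp_\Omega$. On it $v=X_E$, and this field is tangent to $\Sreg$ because $X_EE=0$. So \eqref{E:transport} gives $\frac{\mathrm d}{\mathrm dt}\int a\dd\gamma_t=\int X_Ea\dd\gamma_t$ for $a\in C_c^\infty(\Sreg)$. Suppose that $a$ is supported in the domain of $\Phi_{-t}$. For $t'$ between $0$ and $t$, the functions $a\circ\Phi_{t-t'}$ are supported in a fixed compact subset of $\Sreg$. The function $t'\mapsto\int a\circ\Phi_{t-t'}\dd\gamma_{t'}$ then has zero derivative. Hence $\int a\dd\gamma_t=\int a\circ\Phi_t\dd\gamma_0$.
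\end{proof}

\section{Quantum ergodicity and observability}\label{S:QE}

\subsection{The Weyl measure}

The density $\mathrm dx$ induces a Haar measure on each $\g_x$. Let $\mu_x$ be the corresponding Plancherel measure. Its null sets are those whose preimage in $\g_x^*$ is Lebesgue null \cite[Section~4.3]{CG}. We define $\w$ by
\[\int a\dd\w=c\int_M\int\sum_{j:\,E_j(\omega)\le1}a(\omega,E_j(\omega))\dd\mu_x(\omega)\dd x,\]
where $c$ makes the total mass equal to $1$. The next proof shows that the integral is finite. By Lemma~\ref{L:bands}, we have $\mathcal V=\{X_E\}$ at $\w$-almost every point of $\Sp_\Omega$.

\begin{prop}\label{P:Weyl}
The family $u^\w_h=N(h^{-2})^{-1/2}(\varphi_j)_{\lambda_j\le h^{-2}}$ has semiclassical measure $\w$.
\end{prop}

\begin{proof}
Let $Q=\sum\nu_i$. By \cite[Theorem~A]{CHT2}, the kernel of $h^Qe^{-tH}$ at $(x,\exp(\sum y_ih^{\nu_i}X_i)x)$ converges to the heat kernel of $\g_x$ at $y$, locally uniformly in $(x,y)$. With the Plancherel formula, this gives
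\[h^Q\Tr\bigl(k^*ke^{-tH}\bigr)\longrightarrow\int_M\int\Tr\bigl(\pi_\omega(k_0^*k_0)e^{-tH_\omega}\bigr)\dd\mu_x\dd x\]
for $k\in C_c^\infty(\TT)$ and $t>0$. It also gives $h^QN(h^{-2})\le h^Q\Tr e^{1-H}\le C$.

Both sides of the limit are Laplace transforms of positive measures on $\R_+$. The sets $\{E_j=b\}$, $b>0$, are disjoint dilates of each other, so they are $\mu_x$-null. Hence the limit measure has no atom at $1$. Let $P_\omega=1_{[0,1]}(H_\omega)$. The continuity theorem for Laplace transforms yields
\[h^Q\sum_{\lambda_j\le h^{-2}}\|k\varphi_j\|^2\longrightarrow\int_M\int\|\pi_\omega(k_0)P_\omega\|_{\rm HS}^2\dd\mu_x\dd x .\]
Taking $k=e^\varepsilon$ and using Fatou's lemma, we see that the field $P_\omega\in\mathcal H_\omega\otimes\overline{\mathcal H_\omega}$ is square integrable. It defines the same functional on $C^*(\gr(\F))$ as the family $h^{Q/2}(\varphi_j)_{\lambda_j\le h^{-2}}$. This family therefore has measure $\w/c$, and we normalize.
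\end{proof}

\subsection{Equidistribution of eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{T3}\,$(1)$]
For a set of indices $J$, let $\gamma^J$ be the measure of the family obtained from $u_h^\w$ by keeping the components $j\in J$. By additivity, $\gamma^J\le\w$. The group $U(t)$ multiplies each component by a phase, so it does not change the measure. Theorem~\ref{T:transport} then gives $\int X_Ea\dd\gamma^J=0$ for all $a\in C_c^\infty(\Omega\times\R)$. So if $\gamma^J\neq0$, it is a multiple of $\rho\w$ for an invariant density $\rho$. Taking all indices, we see that $\w_M\in\mathcal K$.

Let $f\in C(M)$ be real, let $\varepsilon>0$, and put
\[m(f)=\max_{\nu\in\mathcal K}\int f\dd\nu,\qquad J=\{j:\la f\varphi_j,\varphi_j\ra\ge m(f)+\varepsilon\}.\]
Suppose that $J$ has positive upper density. We can then choose the sequence $h\to0$ so that $\gamma^J\ne0$. The mean of $f$ for $\gamma^J$ is at least $m(f)+\varepsilon$ by the definition of $J$. It is at most $m(f)$ by the previous paragraph. So $J$ has density zero.

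Let $f$ run over a countable dense set and $\varepsilon$ over a sequence tending to $0$. A diagonal argument gives a set of density one that meets each of the sets $J$ in finitely many points. Any weak limit $\nu$ along it satisfies $\int f\dd\nu\le m(f)$ for all $f$. Since $\mathcal K$ is convex and compact, $\nu\in\mathcal K$ by the Hahn--Banach theorem.
\end{proof}

The converse rests on the following result, which shows that the flow can be read in the matrix elements of the eigenfunctions.

\begin{prop}\label{P:corr}
Assume that the flow is complete, and let $f\in C^\infty(M)$ be real. Then $\Phi_t$ preserves $\w$ and, as $\lambda\to\infty$,
\[\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}\sum_k|\la f\varphi_j,\varphi_k\ra|^2\,e^{\ii t\lambda^{s/2-1}(\lambda_k-\lambda_j)}\longrightarrow\int(f\circ\Phi_t)\,f\dd\w .\]
\end{prop}

\begin{proof}
Invariance follows from Theorem~\ref{T2} applied to $u_h^\w$. Let $g\in C^\infty(M)$ be complex. By Lemma~\ref{L:mult}, $gu_h^\w$ differs by $O(h)$ from a localized family with measure $|g|^2\w$. By Theorem~\ref{T2} and the conservation of mass, the measure at time $t$ is $(\Phi_t)_*(|g|^2\w)$. Thus
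\[\lim\la fU(t)gu_h^\w,U(t)gu_h^\w\ra=\int(f\circ\Phi_t)|g|^2\dd\w .\]
Polarizing in $g$, we get the limit of $\la fU(t)u_h^\w,U(t)fu_h^\w\ra$. For $\lambda=h^{-2}$ this is the sum in the statement. The limit does not depend on the sequence or on the ultrafilter, so it is a true limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}\,$(2)$]
If $\rho$ is an invariant density, the proof of Theorem~\ref{T2} applies to the constant family $\rho\w$, and shows that $\rho\circ\Phi_t=\rho$ almost everywhere. Conversely, a bounded probability density that is invariant under the flow is an invariant density, as one sees by differentiating $\int(a\circ\Phi_t)\rho\dd\w$ at $t=0$.

Let $\bar f$ be the projection of $f$ on the $\Phi$-invariant functions in $L^2(\w)$. Then (a) says that $\bar f=0$ for all $f\in C^\infty(M)$ with $\int f\dd\w_M=0$. By Birkhoff's theorem, this is equivalent to (b).

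The sum in Proposition~\ref{P:corr} is the Fourier transform of a positive measure $m_\lambda$ on $\R$. By L\'evy's theorem, $m_\lambda$ converges weakly to the spectral measure $m$ of $f$ for the flow. The double limit in (c) is $\lim_\varepsilon\limsup_\lambda m_\lambda([-\varepsilon,\varepsilon])=m(\{0\})=\|\bar f\|^2$. So (a) is equivalent to (c).
\end{proof}

\subsection{The geometric control condition}

\begin{proof}[Proof of Corollary~\ref{C:control}]
Suppose that the conclusion fails. Then there are a non-empty open set $B\subset\Sreg$ and a compact set $B'\subset\Sreg$ lying over $M\setminus\overline O$, such that $B\subset B'$, and such that $\Phi_t(B)\subset B'$ for $0\le t\le T$ if $s=2$.

Proposition~\ref{P:Weyl} holds with the threshold $1$ replaced by any $R$. This gives a localized family whose measure charges every non-empty open subset of $B$. Choose $a\in C_c^\infty(\Omega)$ and $\chi\in C_c^\infty(\R)$ such that the restriction of $a(\omega)\chi(E)$ to $\Sp$ is non-zero and supported in $B$. By Lemma~\ref{L:slow}, $a$ is a uniform limit of Casimirs on $\Sp\cap\{E\le R\}$. So for each $\varepsilon>0$, Lemma~\ref{L:mult} gives a localized family $u_h$ whose measure $\gamma_0$ has mass $1$ and satisfies $\gamma_0(B)\ge1-\varepsilon$.

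Let $\bar\gamma$ be the measure of $(e^{-\ii t\Delta}u_h)_{0\le t\le T}$. It has mass $T$. We have $e^{-\ii t\Delta}=U(h^{s-2}t)$. As in \eqref{E:average}, the restriction of $\bar\gamma$ to $\Sp_\Omega$ is therefore $\int_0^T\gamma_t\dd t$ if $s=2$, and $T\gamma_0$ if $s\ge3$. In both cases $\bar\gamma(B')\ge T(1-\varepsilon)$. Summing the observability inequality over the components of $u_h$ and passing to the limit, we get $1\le CT\varepsilon$. This is false for small $\varepsilon$.
\end{proof}

\section{Examples of Hamiltonian dynamics on the cone}\label{S:ex}

In all the examples below, the complement of $\Omega$ is Plancherel null. We use the following observation. If the flow is complete and almost all trajectories equidistribute towards one measure on $M$, then this measure is $\w_M$, because $\w$ is invariant.

\begin{ex}[flat orbits]\label{X:flat}
Suppose that the stabilizer of every generic point is the top layer $F^r/F^{r-1}$. A generic orbit is then the affine space of all linear forms with a given restriction to this layer. So $\Omega$ is identified with an open subset of $\Sigma=(F^{r-1})^\perp\subset T^*M$. This identification is a section $\sigma$, and $\delta_{1/h}\circ\sigma=h^{-r}\sigma$. By Theorem~\ref{T1}, $s=r$, and $\Pi$ is the inverse of the restriction of the symplectic form to $\Omega\subset\Sigma$. For $r=1$ we find $T^*M$ and the geodesic flow.
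\end{ex}

\begin{ex}[contact manifolds]
Let $F^1=\ker\alpha$ be a contact distribution with any metric, and let $\pm\ii b_1(x),\dots,\pm\ii b_d(x)$ be the eigenvalues of $\mathrm d\alpha$ on $F^1$, with $b_j>0$. Then $\Omega=\{\lambda\alpha_x:\lambda\ne0\}$ and $s=2$. The eigenvalues of $H_\omega$ are
\[E_k=|\lambda|\sum_j(2k_j+1)b_j(x),\qquad k\in\mathbb N^d.\]
So each Landau level moves along its own contact flow. If the $b_j$ are constant, with arbitrary resonances, these flows are the Reeb flow at constant speeds. Theorem~\ref{T3} then gives quantum ergodicity when the Reeb flow is ergodic. For $d=1$ this is due to \cite{CHT1}, and for equal $b_j$ to \cite{B2}.
\end{ex}

\begin{ex}[rolling surfaces]
Let $S_1,S_2$ be closed connected oriented surfaces with constant negative curvatures $K_1\ne K_2$. The unit tangent bundle of $S_i$ has a frame $X_i,Y_i,V_i$, where $X_i$ generates the geodesic flow and
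\[[V_i,X_i]=Y_i,\qquad[V_i,Y_i]=-X_i,\qquad[X_i,Y_i]=K_iV_i .\]
Let $\widetilde M$ be the product of the two unit tangent bundles, and let $M$ be its quotient by the circle action generated by $V=V_1+V_2$. The rolling structure on $M$ is induced by the orthonormal frame $X=X_1+X_2$, $Y=Y_1+Y_2$. Its second layer is spanned by $V_1$, and its third by $X_1$ and $Y_1$.

Write $p_Z$ for the momentum of a field $Z$. Functions on $T^*M$ are circle invariant functions on $\{p_V=0\}\subset T^*\widetilde M$. We use the variables $(\xi,\eta)=h(p_X,p_Y)$, $\zeta=h^2p_{V_1}$ and $\lambda=h^3(p_{X_1},p_{Y_1})$. The functions $C_i=p_{X_i}^2+p_{Y_i}^2+K_ip_{V_i}^2$ commute with the six momenta of the frame. We have
\[h^6C_1=|\lambda|^2+O(h^2),\qquad h^4(C_2-C_1)=c+O(h^2),\qquad c=(K_2-K_1)\zeta^2-2(\lambda_1\xi+\lambda_2\eta).\]
The generic orbits are those with $\lambda\ne0$, and they are labelled by $(\lambda,c)$. Using the circle action to arrange $\lambda=(|\lambda|,0)$, we get $\Omega\cong\widetilde M\times\{(|\lambda|,c)\}$.

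The Hamiltonian fields of the two extensions above fix the momenta. They are respectively $O(h^3)$ and $-2h(\lambda_1X+\lambda_2Y)+O(h^2)$. Hence $s=1$, $X_{|\lambda|}=0$ and $X_c=-2|\lambda|X$. The operator $H_\omega$ is the quartic oscillator
\[-|\lambda|^2\partial_t^2+\frac{\bigl((K_2-K_1)t^2-c\bigr)^2}{4|\lambda|^2}.\]
Its eigenvalues $E_j(|\lambda|,c)$ are simple. They are analytic and unbounded in $c$, so $\partial_cE_j\ne0$ almost everywhere. The flow is complete and fixes $(|\lambda|,c)$. On $\widetilde M$ it is the product of the two geodesic flows, at speed $-2|\lambda|\partial_cE_j$. Both geodesic flows are mixing, so their product is ergodic. Theorem~\ref{T3} now gives Corollary~\ref{C:examples}\,(1), and $\w_M$ is the image of the Liouville measure of $\widetilde M$.
\end{ex}

\begin{ex}[quotients of $\mathrm{SL}_r(\R)$]
Let $M=\Gamma\backslash\mathrm{SL}_r(\R)$, with $\Gamma$ a cocompact lattice. For $1\le j<r$, let $\mathfrak s_j$ be the span of the matrices $e_{a,a+j}$, with indices modulo $r$. Let $\mathfrak s_r=\mathfrak a$ be the diagonal subalgebra. This is a grading of $\mathfrak{sl}_r$ modulo $r$, and $[\mathfrak s_1,\mathfrak s_j]=\mathfrak s_{j+1}$ for $j<r$. So $F^1=\mathfrak s_1$ generates the left invariant filtration $F^j=\mathfrak s_1\oplus\dots\oplus\mathfrak s_j$, which has depth $r$.

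Let $\xi\in\g_x^*$ have restriction $\lambda$ to $\mathfrak a$. The form $\xi([\cdot,\cdot])$ vanishes on $\mathfrak s_i\times\mathfrak s_j$ for $i+j>r$. For $i+j=r$, it pairs $e_{ab}$ with $e_{ba}$, with value $\lambda_a-\lambda_b$. When these numbers are all non-zero, its kernel is $\mathfrak a$. By Example~\ref{X:flat}, $s=r$, and $\Omega$ is an open subset of full measure in $\Sigma=M\times\mathfrak a^*$.

For $A\in\mathfrak a$, the Hamiltonian flow of $p_A$ on $T^*M$ is the lift of the right translation by $\exp(tA)$. It preserves $\Sigma$ and fixes $\lambda$. The eigenvalues $E_j$ depend only on $\lambda$. So $X_{E_j}$ is the left invariant field $\mathrm dE_j(\lambda)\in\mathfrak a$, for almost every $\lambda$. This element is non-zero, because $E_j$ is positive and homogeneous of degree $2/r$. By Moore's theorem \cite{Mo}, its flow on $M$ is ergodic.

The measure $\w$ is the product of the Haar measure and a measure in $(\lambda,E)$. Let $\rho$ be an invariant density, and test the invariance on products $a_1(x)a_2(\lambda,E)$. For almost every $(\lambda,E)$, the function $\rho(\cdot,\lambda,E)$ is invariant under an ergodic flow, hence constant. So $\mathcal K$ consists of the Haar measure alone, which proves Corollary~\ref{C:examples}\,(2). For $r\ge3$, Corollary~\ref{C:control} shows that the Schr\"odinger equation on these manifolds is observable from an open set only if this set is dense, although almost all eigenfunctions equidistribute.
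\end{ex}

\end{document}
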